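\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SAut}{\Sigma\mathrm{Aut}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Sym}{\mathfrak{S}}

\newtheorem{thintro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pr}[theo]{Proposition}
\newtheorem{lm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\title{The Hatcher--Wahl conjecture for automorphism groups of free products: optimal range and a counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hatcher and Wahl conjectured that $H_i(\Aut(G^{*n}))\to H_i(\Aut(G^{*n+1}))$ is bijective for every group $G$ once $n\geq 2i+2$. We prove this for all finitely generated groups and find the best bound in each degree: $n\geq 2i+1$ for $i=1,2,3$, and $n\geq 2i$ for $i\geq4$. We also show that the conjecture is false for countable groups: for $G=\Z/2*\Z/3*\Z/4*\cdots$, the map is not surjective for any $n$ and any $i\geq1$. The first result comes from Nielsen reduction applied to the poset of free decompositions, the second from quasimorphisms.

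\bigskip
\begin{center}{\bf Résumé}\end{center}

Nous établissons la conjecture de stabilité de Hatcher et Wahl pour tous les groupes de type fini, avec la borne optimale en chaque degré, et nous la réfutons pour les groupes dénombrables.
\end{abstract}

\section*{Introduction}

An automorphism of a free power $G^{*n}$ extends to $G^{*n+1}$ by the identity on the last factor. In integral homology this gives maps
$$\alpha^G_{n,i}:H_i(\Aut(G^{*n}))\longrightarrow H_i(\Aut(G^{*n+1})).$$

\noindent For $G=\Z$, these are bijective when $n\geq 2i+2$, by work of A.~Hatcher, K.~Vogtmann and N.~Wahl \cite{HV,HV2}. Hatcher and Wahl \cite{HW} obtained the same range for many fundamental groups of $3$-manifolds, and conjectured it for all groups \cite[Conjecture 1.4]{HW}. G.~Collinet, A.~Djament and J.~Griffin \cite{CDG} proved it when $G$ is a finite free product of freely indecomposable groups, none of them infinite cyclic. O.~Randal-Williams and Wahl \cite{RWW} added twisted coefficients in the cases coming from $3$-manifolds.

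\smallskip\noindent The range has since been improved for $G=\Z$. R.~Hepworth \cite{Hep} reached $n\geq 2i+1$ with field coefficients; see also \cite[\S\,18]{GKRW}. K.~Wang \cite{Wan} recently obtained a range of slope $2/3$ with coefficients in $\FF_2$. To our knowledge the conjecture has remained open for general finitely generated groups with a free factor $\Z$, and for infinite free products.

\medskip
The two theorems below settle it. By Grushko's theorem, the first applies to all finitely generated groups.

\begin{thintro}\label{A}
Let $G$ and $K$ be finite free products of freely indecomposable groups, infinite cyclic factors being allowed. The map
$$H_i(\Aut(K*G^{*n}))\to H_i(\Aut(K*G^{*n+1})),$$
and in particular $\alpha^G_{n,i}$, has the following properties.
\begin{itemize}
\item[\rm(a)] It is surjective for $n\geq 2i$ and bijective for $n\geq 2i+1$.
\item[\rm(b)] It is also bijective for $n=2i$, except possibly when $i\in\{1,2,3\}$ and $G$ has exactly one infinite cyclic factor.
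\end{itemize}
These bounds are optimal in every degree $i\geq1$: the map $\alpha^{\Z/2}_{2i-1,i}$ is not surjective, and $\alpha^{\Z}_{2i,i}$ is not injective for $i=1,2,3$.
\end{thintro}

\begin{thintro}\label{B}
Let $G=G_1*G_2*\cdots$ be an infinite free product of nontrivial, finitely generated, freely indecomposable groups. Suppose that no $G_l$ is infinite cyclic and that each isomorphism type occurs finitely many times. Then for all $n\geq0$ and $i\geq1$, the cokernel of $\alpha^G_{n,i}$ contains a free abelian group of infinite rank.
\end{thintro}

Theorem \ref{A} follows from a statement about symmetric automorphisms, in which the factors need not be indecomposable. A \emph{marked group} is a group
$$\Gamma=\big(\ast_{e\in E}G_e\big)*F_k,$$
where $E$ is finite, the $G_e$ are nontrivial and $F_k$ is free of finite rank $k$, together with the set of all conjugates of the $G_e$. These conjugates are the \emph{peripheral subgroups}. Isomorphisms of marked groups are required to respect them, and we write $\SAut(\Gamma)$ for the automorphism group in this sense.

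The \emph{rank} of $\Gamma$ is $r(\Gamma)=\mathrm{card}(E)+k$. A marked group $X$ of rank one is either \emph{peripheral} ($k=0$) or \emph{free} ($k=1$). The \emph{multiplicity} of $X$ in $\Gamma$ is the number of $G_e$ isomorphic to $X$ in the first case, and is $k$ in the second.

\begin{thintro}\label{C}
Let $\Gamma$ be a marked group, and $X$ a marked group of rank one with multiplicity $n$ in $\Gamma$. Consider the map $H_i(\SAut(\Gamma))\to H_i(\SAut(\Gamma*X))$.
\begin{itemize}
\item[\rm(a)] If $X$ is peripheral, it is always injective, and it is bijective for $n\geq 2i$.
\item[\rm(b)] If $X$ is free, it is surjective for $n\geq 2i$ and bijective for $n\geq 2i+1$.
\item[\rm(c)] If $X$ is free, it is surjective for $2n>3i$ and bijective for $2n>3i+3$.
\end{itemize}
\end{thintro}

Part (a) contains the main theorem of \cite{CDG}, which concerns the case $k=0$. Part (c) uses the theorem of Wang's preprint \cite{Wan}, quoted as (W) in \S\,\ref{rappels}. Elsewhere, that theorem enters only in Theorem \ref{A}(b), when $i\geq4$ and $G$ has exactly one infinite cyclic factor.

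\medskip
Here is the plan of the proofs.

\smallskip\noindent In Section \ref{s1} we let $\SAut(\Gamma)$ act on the poset $D(\Gamma)$ of free decompositions of $\Gamma$. Filtering this poset reduces Theorem \ref{C} to known stability results, provided that the proper decompositions form a poset with reduced homology only in its top dimension (Theorem \ref{critere}).

\smallskip\noindent Section \ref{s2} proves that property. We well-order the finest decompositions so that minimality can be tested on two factors at a time (Proposition \ref{paires}). A shelling argument then concludes. Neither $3$-manifolds nor a contractibility theorem for an outer space are needed.

\smallskip\noindent Section \ref{s3} shows that the bounds are optimal and proves Theorem \ref{B}. For the latter, we use quasimorphisms on $\Aut(B^{*n+1})$ that vanish on $\Aut(B^{*n})$, for suitable finitely generated groups $B$. Infinitely many of them assemble into a true homomorphism.

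\medskip\noindent{\em Note.} For free groups, the connectivity of the poset of decompositions is due to Hatcher and Vogtmann \cite{HV}, who derived it from their degree theorem; see also \cite{PW}. Its use to obtain good stable ranges is the method of \cite{Hep} and \cite{GKRW}, and we claim nothing new for $\Aut(F_n)$ itself. B.~Brück and K.~Piterman \cite{BP} prove connectivity results for a different family of complexes attached to free products, the complexes of partial bases. When $k=0$, Griffin \cite{Gri} computes the homology of $\SAut(\Gamma)$, and our gain over \cite{CDG} in that case is only in the constant and the injectivity.

\section{Free decompositions and homological stability}\label{s1}

\begin{nota}
Homology has integer coefficients unless stated otherwise. For a poset $D$, we write $C_*(D)$ for the chain complex of its order complex. For a group $P$ and a complex $N$ of $P$-modules, $C_*(P;N)$ is the total bar complex.

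We say that a complex \emph{starts in degree $a$}, with $a$ real, if its homology vanishes in all degrees less than $a$. By the Künneth formula, if two nonnegatively graded complexes of free abelian groups start in degrees $a$ and $b$, their tensor product starts in degree $a+b$.
\end{nota}

\subsection{Frames and decompositions}

Let $\Gamma$ be a marked group. A \emph{frame} of $\Gamma$ is a finite set $f$ of subgroups whose free product is $\Gamma$, consisting of one peripheral subgroup from each conjugacy class and of some further infinite cyclic groups, the \emph{free members}. Killing the peripheral subgroups shows that there are $k$ free members, and that these meet every peripheral subgroup trivially. The group $\SAut(\Gamma)$ acts transitively on frames, and it realises every permutation of isomorphic members of a frame.

A \emph{factor} of $\Gamma$ is a subgroup $B$ generated by a subset $f_0$ of a frame $f$. Free factors are malnormal retracts, so the peripheral subgroups contained in $B$ are the $B$-conjugates of the peripheral members of $f_0$. Thus $B$ is a marked group with frame $f_0$. We shall use the following \emph{exchange property}: if $f_0'$ is any frame of $B$, then $(f\setminus f_0)\cup f_0'$ is a frame of $\Gamma$.

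A \emph{decomposition} of $\Gamma$ is the set $\tau$ of factors generated by the parts of a partition of some frame. These factors are its \emph{blocks}. Write $\tau\leq\tau'$ if each block of $\tau$ lies in a block of $\tau'$. This defines a poset $D(\Gamma)$, which is a point if $\Gamma$ is trivial. Otherwise it has greatest element $\{\Gamma\}$, and we put $\overline D(\Gamma)=D(\Gamma)\setminus\{\{\Gamma\}\}$.

\begin{lm}\label{intervalles}
For $\tau\in D(\Gamma)$, the poset $D(\Gamma)_{\geq\tau}$ is the poset of partitions of the set $\tau$, and taking unions gives an isomorphism $\prod_{B\in\tau}D(B)\to D(\Gamma)_{\leq\tau}$.
\end{lm}

\begin{proof}
Let $\tau_1\leq\tau_2$ and $B\in\tau_2$. The retraction onto $B$ that kills the other blocks of $\tau_2$ shows that $B$ is generated by the blocks of $\tau_1$ it contains. This gives the first assertion, and shows that those blocks form a decomposition of $B$. Conversely, by the exchange property, a union of decompositions of the blocks of $\tau$ is a decomposition of $\Gamma$.
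\end{proof}

Hence the frames are the minimal elements of $D(\Gamma)$, and $\tau$ has height
$$h(\tau)=\sum_{B\in\tau}(r(B)-1).$$
A marked group $B$ of rank $r\geq1$ is called \emph{spherical} if $H_q(D(B),\overline D(B))=0$ for $q\neq r-1$. We put $\St(B)=H_{r-1}(D(B),\overline D(B))$. This abelian group is free, since $D(B)$ has dimension $r-1$.

\subsection{Transfers and known stability results}\label{rappels}

For the rest of this section, fix a marked group $X$ of rank one, and a marked group $\Gamma_0$ in which $X$ has multiplicity zero. Put
$$\Gamma_n=\Gamma_0*X^{*n},\qquad P_n=\SAut(\Gamma_n),\qquad W_n=\Aut(X)\wr\Sym_n .$$
The map of Theorem \ref{C} is then the stabilisation $s:H_i(P_n)\to H_i(P_{n+1})$.

\begin{rem}
The next proof is A.~Dold's transfer argument \cite{Dol}.
\end{rem}

\begin{lm}\label{dold}
The maps $H_*(W_{n-1})\to H_*(W_n)$ are injective. If $X$ is peripheral, so are the maps $H_*(P_{n-1})\to H_*(P_n)$.
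\end{lm}

\begin{proof}
We treat $P_n$. The argument for $W_n$ is the same, with coordinates being forgotten instead of factors being killed.

The group $P_n$ permutes the $n$ conjugacy classes of peripheral subgroups isomorphic to $X$, through the full symmetric group. For $0\leq p\leq n$, let $P_{n,p}$ be the stabiliser of the set formed by the first $p$ classes. Killing the other $n-p$ classes defines a homomorphism $P_{n,p}\to P_p$. Preceded by the transfer, it gives $t_{n,p}:H_*(P_n)\to H_*(P_p)$, and $t_{n,n}$ is the identity.

For $0<p<n$, the group $P_{n-1}$ has two orbits on the sets of $p$ classes, according to whether the last class belongs to the set. The double coset formula therefore reads
$$t_{n,p}\,s=t_{n-1,p}+s\,t_{n-1,p-1}.$$
For $p=0$ the last term is absent. Let $R_p=H_*(P_p)/sH_*(P_{p-1})$, with $R_0=H_*(P_0)$, and let $t_n:H_*(P_n)\to\bigoplus_{p\leq n}R_p$ be induced by the $t_{n,p}$. Then $t_ns=(t_{n-1},0)$.

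If $t_{n-1}$ is injective, so is $s$. So is $t_n$, because the vanishing of the last component of $t_n(x)$ puts $x$ in the image of $s$. Since $t_0$ is the identity, induction concludes.
\end{proof}

We use three results from the literature.
\begin{itemize}
\item[(N1)] The map $H_q(W_{m-1})\to H_q(W_m)$ is surjective for $2q<m$ (\cite{Nak}; \cite[Theorem D]{RWW}). With Lemma \ref{dold}, this says that $C_*(W_m,W_{m-1})$ starts in degree $m/2$.
\item[(N2)] For $p$ prime, $\bigoplus_mH_*(\Sym_m;\FF_p)$ is a free graded commutative algebra, polynomial if $p=2$ (\cite{Nak}; \cite[I.4]{CLM}). One generator is the class $\sigma\in H_0(\Sym_1;\FF_p)$ of a point, and multiplication by $\sigma$ is stabilisation. For $p=2$, the nonzero class $\xi\in H_1(\Sym_2;\FF_2)$ is another generator. For $p$ odd, all generators other than $\sigma$ lie in groups $H_q(\Sym_m;\FF_p)$ with $q\geq m$.
\item[(W)] $H_d(\Aut(F_m),\Aut(F_{m-1});\FF_2)=0$ for $d<\frac23(m-1)$ \cite[Theorem 1.5(ii)]{Wan}.
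\end{itemize}

\subsection{Homological stability}

\begin{rem}
Splitting off the blocks isomorphic to $X$ plays the role of splitting off loops at the base point in \cite{HV}. That a vanishing statement in rank two leads to slope $2/3$ is an idea of \cite[\S\,18]{GKRW}.
\end{rem}

We declare certain factors to be \emph{small}, and define groups $Q_m$, in one of two ways.
\begin{itemize}
\item[(I)] A factor is small if it is isomorphic to $X$ as a marked group, and $Q_m=W_m$.
\item[(II)] Here $X$ is assumed free. A factor is small if it contains no peripheral subgroup, and $Q_m=\Aut(F_m)$.
\end{itemize}
In both cases, every block of a decomposition of a small factor is small. The decompositions of $\Gamma_j$ having at least one small block therefore form a lower ideal $D^\circ(\Gamma_j)$. Put
$$M_j=C_*\big(P_j;\,C_*(D(\Gamma_j),D^\circ(\Gamma_j))\big).$$
By convention, $C_*(Q_0,Q_{-1})=\Z$.

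\begin{pr}\label{filtration}
For $n\geq1$, the homology $H_*(P_n,P_{n-1})$ is computed by a complex with a finite increasing filtration whose quotients, indexed by $0\leq j\leq n$, are quasi-isomorphic to
$$M_j\otimes C_*(Q_{n-j},Q_{n-j-1}).$$
The inclusion of the step $j=0$ induces the natural map $H_*(P_0\times Q_n,P_0\times Q_{n-1})\to H_*(P_n,P_{n-1})$.
\end{pr}

\begin{proof}
The poset $D(\Gamma_n)$ is contractible, so $C_*(P_n;C_*(D(\Gamma_n)))$ computes $H_*(P_n)$. For a decomposition $\tau$, let $S(\tau)$ be the free product of its small blocks and $B(\tau)$ that of the others. Call the multiplicity $j$ of $X$ in $B(\tau)$ the \emph{level} of $\tau$. The pair $(B(\tau),S(\tau))$ lies in the $P_n$-orbit of $(\Gamma_j,X^{*n-j})$, and the stabiliser of the latter pair is $P_j\times\SAut(X^{*n-j})$.

If $\tau'\leq\tau$, the level of $\tau'$ is at most that of $\tau$, with equality exactly when the two associated pairs coincide. We may thus filter $C_*(D(\Gamma_n))$ by the level of the greatest element of a chain.

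Let $D^{s}(X^{*m})$ be the poset of decompositions of $X^{*m}$ all of whose blocks are small. By Lemma \ref{intervalles}, the $j$-th quotient of the filtration is induced from the complex of $P_j\times\SAut(X^{*n-j})$-modules
$$C_*\big(D(\Gamma_j)\times D^s(X^{*n-j}),\ D^\circ(\Gamma_j)\times D^s(X^{*n-j})\big).$$
In case (I), $D^s(X^{*m})$ is the discrete set of frames, which is $\SAut(X^{*m})/W_m$. In case (II), it is the contractible poset $D(F_m)$. Shapiro's lemma and the Eilenberg--Zilber theorem therefore identify the $j$-th quotient of $C_*(P_n;C_*(D(\Gamma_n)))$ with $M_j\otimes C_*(Q_{n-j})$, up to quasi-isomorphism.

The map $D(\Gamma_{n-1})\to D(\Gamma_n)$ that adds the last copy of $X$ as a block is equivariant and preserves levels. On the $j$-th quotient, for $j<n$, it induces the identity of $M_j$ tensored with the stabilisation $C_*(Q_{n-j-1})\to C_*(Q_{n-j})$. Its mapping cone is the required filtered complex. For the last assertion, note that $D^\circ(\Gamma_0)$ is empty and $D(\Gamma_0)$ is contractible.
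\end{proof}

\begin{lm}\label{rang2}
For $F_2$ marked with no peripheral subgroup, $H_0(\Aut(F_2);\St(F_2))=0$.
\end{lm}

\begin{proof}
Let $W=\Aut(\Z)\wr\Sym_2$ be the stabiliser of the frame given by a basis $x,y$. The module $\St(F_2)$ is the kernel of the augmentation $\Z[\Aut(F_2)/W]\to\Z$. Its group of coinvariants is thus the cokernel of $H_1(W)\to H_1(\Aut(F_2))$.

By Nielsen's theorem, $\Aut(F_2)$ is generated by $W$ and $\theta:(x,y)\mapsto(y,(xy)^{-1})$. The element $\theta$ has order $3$ and is conjugated to its inverse by $(x,y)\mapsto(y^{-1},x^{-1})$. Its class in $H_1$ is therefore zero.
\end{proof}

\begin{lm}\label{bornes}
Assume that all nontrivial marked groups are spherical. Then $M_j$ starts in degree $j/2$ in case {\rm(I)}, in degree $2j/3$ in case {\rm(I)} if $X$ is free, and in degree $j$ in case {\rm(II)}.
\end{lm}

\begin{proof}
Filter $C_*(D(\Gamma_j),D^\circ(\Gamma_j))$ by the height of the greatest element of a chain. The associated graded complex is the sum, over the decompositions $\tau$ with no small block, of the complexes $C_*(D(\Gamma_j)_{\leq\tau},D(\Gamma_j)_{<\tau})$. By Lemma \ref{intervalles} and sphericity, such a complex has homology $\St(\tau)=\bigotimes_{B\in\tau}\St(B)$, concentrated in degree $h(\tau)$. So $H_d(M_j)$ vanishes as soon as all the groups
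$$H_{d-h(\tau)}(\mathrm{Stab}(\tau);\St(\tau))$$
vanish. Let $\nu(B)$ be the multiplicity of $X$ in $B$, so that $\sum_{B\in\tau}\nu(B)=j$.

In case (I), a block with $\nu(B)\geq1$ has $r(B)\geq\max(2,\nu(B))$. Hence $r(B)-1\geq\nu(B)/2$ for every block, and $h(\tau)\geq j/2$. In case (II), each block contains a peripheral subgroup, so $r(B)-1\geq\nu(B)$ and $h(\tau)\geq j$.

Finally, consider case (I) with $X$ free. Let $u$ be the number of blocks isomorphic to the marked group $F_2$ of Lemma \ref{rang2}. Every other block either contains a peripheral subgroup or has rank at least $3$, and so satisfies $r(B)-1\geq\frac23\nu(B)$. Thus $h(\tau)+u\geq 2j/3$.

By Lemma \ref{rang2} and the Künneth formula, the normal subgroup $\prod_{B\in\tau}\SAut(B)$ of $\mathrm{Stab}(\tau)$ has no homology with coefficients in $\St(\tau)$ in degrees less than $u$. The Lyndon--Hochschild--Serre spectral sequence gives the same for $\mathrm{Stab}(\tau)$, which proves the bound $2j/3$.
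\end{proof}

\begin{theo}\label{critere}
If all nontrivial marked groups are spherical, then Theorem \ref{C} holds.
\end{theo}

\begin{proof}
There are three steps.

\smallskip\noindent A] Apply Proposition \ref{filtration} in case (I). By Lemma \ref{bornes} and (N1), the $j$-th quotient starts in degree $j/2+(n-j)/2$. Hence
\begin{equation}\label{demi}
H_d(P_n,P_{n-1})=0\quad\text{for }2d<n.
\end{equation}
So $s:H_i(P_n)\to H_i(P_{n+1})$ is surjective for $n\geq 2i$ and bijective for $n\geq 2i+2$. With Lemma \ref{dold}, this proves (a).

\smallskip\noindent B] Let $X$ be free. For (b) it remains to prove injectivity when $n=2i+1$. Put $d=i+1$; we must show that the boundary map $H_d(P_{2d},P_{2d-1})\to H_{d-1}(P_{2d-1})$ is zero.

In case (I), the quotient of index $j>0$ now starts in degree $2j/3+(2d-j)/2>d$. So $H_d(P_{2d},P_{2d-1})$ is a quotient of $H_d(P_0\times W_{2d},P_0\times W_{2d-1})$. By (N1) and the Künneth formula, this last group is $H_d(W_{2d},W_{2d-1})$. The boundary map of the pair $(W_{2d},W_{2d-1})$ vanishes by Lemma \ref{dold}, and naturality concludes.

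\smallskip\noindent C] Let $X$ be free, and let $p$ be an odd prime. Then $H_*(W_m;\FF_p)=H_*(\Sym_m;\FF_p)$, so $C_*(W_m,W_{m-1})\otimes\FF_p$ starts in degree $m$ by (N2). Case (I) with $\Gamma_0$ trivial gives
$$H_d(\Aut(F_m),\Aut(F_{m-1});\FF_p)=0\quad\text{for }d<2m/3.$$
Together with (W), we have vanishing for $d<\frac23(m-1)$ at every prime. The homology groups of $\Aut(F_m)$ are finitely generated \cite{CV}, so the integral complex $C_*(\Aut(F_m),\Aut(F_{m-1}))$ starts in degree $\frac23(m-1)$.

Now let $\Gamma_0$ be arbitrary and use case (II). The $j$-th quotient starts in degree $j+\frac23(n-j-1)\geq\frac23(n-1)$. Thus $H_d(P_{n+1},P_n)=0$ for $3d<2n$, which gives (c).
\end{proof}

\section{Nielsen reduction and sphericity}\label{s2}

Fix a marked group $\Gamma=(\ast_{e\in E}G_e)*F_k$ and a basis $x_1,\dots,x_k$ of $F_k$.

\begin{rem}
The weight introduced below is a geometric form of the order on half-words used in Nielsen's cancellation method, which R.~Lyndon and H.~Zieschang extended to free products (see \cite[I.2]{LS} for free groups). We prove everything we need about it.
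\end{rem}

\subsection{Weights}

Let $T$ be the bipartite graph whose vertices are, on one side, the elements of $\Gamma$ and, on the other, the cosets $gG_e$ and the pairs $\{g,gx_j\}$. Edges are given by membership. This is a Bass--Serre tree \cite{Ser}, and $\Gamma$ acts freely on its edges. The nontrivial vertex stabilisers are exactly the peripheral subgroups. Each of them fixes a single vertex and is transitive on the neighbours of that vertex.

Root $T$ at the vertex $o=1$. Write $|v|=d(o,v)$ for the depth of a vertex $v$, and $T_v$ for the set of descendants of $v$, including $v$. Two sets $T_u$ and $T_v$ are disjoint or nested.

Well-order the children of each vertex arbitrarily. Then well-order all vertices, first by depth, and at equal depth lexicographically along the paths from $o$. This order satisfies:
\begin{itemize}
\item[(O)] if $|u|=|v|$ and $u<v$, then $u'<v'$ for all $u'\in T_u$ and $v'\in T_v$ with $|u'|=|v'|$.
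\end{itemize}
We well-order unordered pairs $\{u,v\}$ of vertices, $u=v$ being allowed, by comparing first the larger entries and then the smaller. Decreasing one entry decreases the pair.

For $g\neq1$, the distance $d(o,g^{-1}o)$ is even and positive. Let $m_g$ be the midpoint of $[o,g^{-1}o]$, and $m_g^+$ its child in the direction of $g^{-1}o$. We have $gm_g=m_{g^{-1}}$. Since $|gv|=d(g^{-1}o,v)$, we also have $|gm_g^+|=|m_g|-1$, and
\begin{equation}\label{trois}
\begin{cases}
|gv|>|v| &\text{if } v\notin T_{m_g},\\
|gv|<|v| &\text{if } v\in T_{m_g^+},\\
|gv|=|v|\ \text{ and }\ gv\in T_{gm_g} &\text{otherwise.}
\end{cases}
\end{equation}
The \emph{weight} of $g$ is the pair $\mu(g)=\{m_g,gm_g\}=\mu(g^{-1})$. The midpoint is the only vertex within distance $|m_g|$ of both $o$ and $g^{-1}o$. Hence
\begin{equation}\label{min}
\max(|v|,|gv|)>|m_g|\ \text{ for } v\neq m_g,\qquad\text{and}\qquad \mu(g)\leq\{v,gv\}\ \text{ for every } v.
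\end{equation}

Let $A$ be a factor of rank one. Its \emph{letters} are its nontrivial elements if $A$ is peripheral, and its two generators if $A$ is free. In the first case, $m_a$ is the vertex fixed by $A$, for every letter $a$. In the second case, a letter fixes no vertex. Consequently a letter determines $A$, and all letters of $A$ have the same weight $\mu(A)$.

For a letter $a$, put
$$c_a=m_a\ \text{ if } am_a\leq m_a,\qquad c_a=m_a^+\ \text{ otherwise.}$$
In particular $c_a=m_a$ when $A$ is peripheral.

\begin{lm}\label{cones}
Let $a$ be a letter of $A$ and $v$ a vertex.
\begin{enumerate}
\item If $av\leq v$, then $v\in T_{c_a}$.
\item If $v\in T_{c_a}$ and $av\neq v$, then $a'v<v$ for some $a'\in A$.
\end{enumerate}
\end{lm}

\begin{proof}
The first point follows from (\ref{trois}) and (O). So does the second when $A$ is free, with $a'=a$. If $A$ is peripheral, then $v$ is a strict descendant of the fixed vertex $m_a$. Choose $a'\in A$ sending the child of $m_a$ in the direction of $v$ to the parent of $m_a$. Then $|a'v|<|v|$.
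\end{proof}

\subsection{Least frames}

Well-order the factors of rank one so that $\mu(A)<\mu(A')$ implies $A<A'$. For two distinct sets of such factors, of the same finite cardinality, put $f<f'$ if the least element of their symmetric difference lies in $f$. This is the lexicographic order on increasing lists. It well-orders the frames of each factor of $\Gamma$, and it is preserved by adjoining to both sets the same set disjoint from them.

A two-element subset $\{A,A'\}$ of a frame is \emph{bad} if it is not the least frame of $A*A'$.

\begin{pr}\label{paires}
A frame of a factor $B$ that contains no bad pair is the least frame of $B$.
\end{pr}

Let $f$ be such a frame. Its letters are the letters of its members. Call two letters \emph{independent} if they are distinct and do not lie in a common peripheral member. Every element of $B$ is given by a word $a_n\cdots a_1$ in the letters of $f$ that is \emph{reduced}, meaning that $a_j^{-1}$ and $a_{j+1}$ are independent for all $j$.

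\begin{lm}\label{disjoints}
If $a$ and $b$ are independent letters of $f$, then $T_{c_a}\cap T_{c_b}=\varnothing$.
\end{lm}

\begin{proof}
If $a$ and $b$ are the two generators of a free member, then $m_a$ and $m_b=am_a$ are distinct vertices of the same depth, and the claim is clear.

Otherwise $a\in A$ and $b\in A'$ for distinct members $A$ and $A'$. For $a'\in A$, put $A''=\langle ba'^{-1}\rangle$ if $A'$ is free, and $A''=a'A'a'^{-1}$ if $A'$ is peripheral. Then $\{A,A''\}$ is a frame of $A*A'$. Since $\{A,A'\}$ is not bad, we cannot have $\mu(A'')<\mu(A')$.

Suppose that $T_{c_a}$ and $T_{c_b}$ meet. By symmetry we may assume $c_b\in T_{c_a}$. We reach a contradiction in each of three cases.

\smallskip\noindent\emph{Case 1: $m_b\in T_{c_a}$ and $am_b\neq m_b$.} By Lemma \ref{cones}, choose $a'\in A$ with $a'm_b<m_b$. If $A'$ is free, (\ref{min}) gives
$$\mu(A'')\leq\{a'm_b,bm_b\}<\{m_b,bm_b\}=\mu(A').$$
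If $A'$ is peripheral, then $\mu(A'')=\{a'm_b,a'm_b\}<\mu(A')$.

\smallskip\noindent\emph{Case 2: $m_b\in T_{c_a}$ and $am_b=m_b$.} Then $A$ is the stabiliser of $m_b$. As $A'\neq A$, the member $A'$ is free. Choose $a'\in A$ sending $m_b^+$ to the parent of $m_b$. We get $\mu(A'')\leq\{a'm_b^+,bm_b^+\}$. Both entries have depth $|m_b|-1$, so $\mu(A'')<\mu(A')$.

\smallskip\noindent\emph{Case 3: $m_b\notin T_{c_a}$.} Then $c_a=c_b=m_b^+$. If $c_a=m_a$, we have $m_a\in T_{c_b}$, and Case 1 or 2 applies with $a$ and $b$ exchanged. If not, both members are free and $m_a^+=m_b^+$; call this vertex $v$. Taking $a'=a$ gives $\mu(A'')\leq\{av,bv\}$. Again both entries have depth $|m_b|-1$, so $\mu(A'')<\mu(A')$.
\end{proof}

\begin{lm}\label{croissance}
If $g=a_n\cdots a_1$ is a reduced word in the letters of $f$ and $n\geq2$, then $\mu(a_j)<\mu(g)$ for every $j$.
\end{lm}

\begin{proof}
Put $v_0=m_g$ and $v_j=a_jv_{j-1}$, so that $\mu(g)=\{v_0,v_n\}$. Replacing $g$ by $g^{-1}$ reverses this sequence, so we may assume $v_0\leq v_n$.

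Let $0<j<n$. Apply Lemma \ref{disjoints} and the first point of Lemma \ref{cones} to the letters $a_j^{-1}$ and $a_{j+1}$. They show that
\begin{equation}\label{pic}
v_{j-1}\leq v_j\quad\Longrightarrow\quad v_j<v_{j+1}.
\end{equation}
Hence either $v_j<v_{j+1}<\dots<v_n$, or $v_0>v_1>\dots>v_j$. In both cases $v_j<v_n$. By (\ref{min}), it follows that
$$\mu(a_j)\leq\{v_{j-1},v_j\}<\{v_0,v_n\}\qquad\text{for }1\leq j<n.$$

It remains to treat $a_n$. If $v_{n-1}\neq m_{a_n}$, then (\ref{min}) gives $|m_{a_n}|<\max(|v_{n-1}|,|v_n|)=|v_n|$, and so $\mu(a_n)<\mu(g)$.

If $v_{n-1}=m_{a_n}$, then $c_{a_n}$ is a descendant of $v_{n-1}$. Put $b=a_{n-1}^{-1}$. Lemma \ref{disjoints} forces $v_{n-1}\notin T_{c_b}$, so $v_{n-2}=bv_{n-1}>v_{n-1}$ by Lemma \ref{cones}. Now (\ref{pic}) gives $v_0>\dots>v_{n-1}$. Therefore $\mu(a_n)=\{v_{n-1},v_n\}<\{v_0,v_n\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{paires}]
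Write $f=\{A_1<\dots<A_r\}$, and let $f'=\{A'_1<\dots<A'_r\}$ be another frame of $B$. Let $j$ be the first index with $A_j\neq A'_j$, and let $g$ be a letter of $A'_j$. Since $g\notin A_1*\dots*A_{j-1}$, its reduced word in the letters of $f$ involves some $A_l$ with $l\geq j$.

If this word has length one, then $A'_j=A_l$, because a letter determines its factor. Otherwise $\mu(A'_j)>\mu(A_l)$ by Lemma \ref{croissance}. In both cases $A'_j\geq A_l\geq A_j$. Hence $A'_j>A_j$, and $f<f'$.
\end{proof}

\subsection{Sphericity}

\begin{rem}
The argument of this paragraph follows the pattern of the recursive atom orderings of A.~Björner and M.~Wachs \cite{BW}. That technique was applied to the finite poset underlying the McCullough--Miller complex in \cite{BMMM}.
\end{rem}

We use the convention $\widetilde H_{-1}(\varnothing)=\Z$. The order complex of a union of upper ideals is the union of their order complexes, so the Mayer--Vietoris sequence applies to such unions.

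Let $V$ be a set with $r\geq2$ elements, and $\Delta$ a nonempty set of two-element subsets of $V$. Denote by $L(V,\Delta)$ the poset of partitions of $V$ into at least two parts, such that some part contains an element of $\Delta$.

\begin{lm}\label{partitions}
We have $\widetilde H_q(L(V,\Delta))=0$ for $q\leq r-4$.
\end{lm}

\begin{proof}
We use induction on $r$, then on the cardinality of $\Delta$. There is nothing to prove for $r=2$. For $r\geq3$, the poset $L(V,\{\delta\})$ has a least element and is contractible.

If $\Delta=\Delta'\sqcup\{\delta\}$ with $\Delta'$ nonempty, then $L(V,\Delta)$ is the union of $L(V,\Delta')$ and $L(V,\{\delta\})$. Their intersection is $L(V/\delta,\Delta'')$, where $V/\delta$ is obtained by identifying the two elements of $\delta$, and $\Delta''$ is the image of $\Delta'$. Its reduced homology vanishes in degrees at most $r-5$, and the Mayer--Vietoris sequence concludes.
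\end{proof}

\begin{theo}\label{spherique}
Every nontrivial marked group is spherical.
\end{theo}

\begin{proof}
Let $r$ be the rank of $\Gamma$. The case $r=1$ is trivial, so let $r\geq2$. As $D(\Gamma)$ is contractible of dimension $r-1$, we must show that $\widetilde H_q(\overline D(\Gamma))=0$ for $q\leq r-3$.

The poset $\overline D(\Gamma)$ is the union of the contractible upper ideals $\overline D(\Gamma)_{\geq f}$, where $f$ runs over the well-ordered set of frames. Let $\Delta_f$ be the set of bad pairs in $f$. By Proposition \ref{paires}, it is nonempty unless $f$ is the least frame.

We claim that a decomposition $\tau\geq f$ lies above a frame $f'<f$ if and only if some block of $\tau$ contains a bad pair of $f$. If a block contains a bad pair, exchange that pair for the least frame of the factor it generates. This gives such an $f'$. If no block does, then $f$ restricts to the least frame of each block, by Proposition \ref{paires}. By Lemma \ref{intervalles}, $f$ is then the least frame below $\tau$. This proves the claim.

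Thus, for every frame $f$ but the first,
$$\overline D(\Gamma)_{\geq f}\ \cap\ \bigcup_{f'<f}\overline D(\Gamma)_{\geq f'}\ \cong\ L(f,\Delta_f).$$
By Lemma \ref{partitions} and the Mayer--Vietoris sequence, adjoining $\overline D(\Gamma)_{\geq f}$ preserves the vanishing of reduced homology in degrees at most $r-3$. Homology commutes with increasing unions, so transfinite induction finishes the proof.
\end{proof}

\subsection{Conclusion}

Theorems \ref{critere} and \ref{spherique} prove Theorem \ref{C}. We now deduce parts (a) and (b) of Theorem \ref{A}.

Mark a finite free product of freely indecomposable groups by taking as the $G_e$ its nontrivial factors that are not infinite cyclic. By Kurosh's theorem \cite[I.5.5]{Ser}, the peripheral subgroups are then the maximal subgroups among those that are nontrivial, freely indecomposable and not infinite cyclic. Hence $\SAut=\Aut$.

One passes from $K*G^{*n}$ to $K*G^{*n+1}$ by adding the rank one factors of $G$ one at a time. When a factor of multiplicity $m\geq1$ in $G$ is added, it already has multiplicity at least $mn$. So Theorem \ref{A}(a) follows from parts (a) and (b) of Theorem \ref{C}.

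For Theorem \ref{A}(b), let $n=2i$ with $i\geq1$. Only the addition of a free factor $\Z$ needs attention. If its multiplicity $m$ is at least $2$, then $mn\geq 2i+1$ and Theorem \ref{C}(b) applies. If $i\geq4$, then $2n>3i+3$ and Theorem \ref{C}(c) applies.

\section{The limits of stability}\label{s3}

\subsection{Optimality of the range}

We prove the last assertion of Theorem \ref{A}.

For $G=\Z/2$, the action on the conjugacy classes of the factors gives split surjections $\Aut(G^{*n})\to\Sym_n$, compatible with stabilisation. The $i$-th power of the generator of $H_1(\Sym_2)$ is a class in $H_i(\Sym_{2i})$. Its reduction modulo $2$ is $\xi^i$, which is not a multiple of $\sigma$, by (N2). So this class does not come from $\Sym_{2i-1}$, and $\alpha^{\Z/2}_{2i-1,i}$ is not surjective.

For $G=\Z$, we use the classes considered by Hepworth \cite{Hep}. Let $t\in H_1(\Aut(F_2))$ be the class of $(x,y)\mapsto(x,yx)$. This automorphism becomes a commutator in $\Aut(F_3)$. Hence the power $t^i\in H_i(\Aut(F_{2i}))$, for the product induced by free products of automorphisms, lies in the kernel of $\alpha^\Z_{2i,i}$.

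The image of $t^i$ in $H_i(\mathrm{GL}_{2i}(\FF_2);\FF_2)$ is the $i$-th block sum power of the nonzero class in $H_1(\mathrm{GL}_2(\FF_2);\FF_2)$. M.~Szymik \cite[Corollary 1.2]{Szy} proved that the third power of that class is nonzero. Therefore $t$, $t^2$ and $t^3$ are all nonzero. This completes the proof of Theorem \ref{A}.

\subsection{Quasimorphisms}

A \emph{quasimorphism} on a group $P$ is a function $q:P\to\mathbf R$ whose \emph{defect} $\sup_{g,g'}|q(gg')-q(g)-q(g')|$ is finite. It is \emph{homogeneous} if $q(g^m)=mq(g)$ for all $g\in P$ and $m\in\Z$. Every quasimorphism $\psi$ is at bounded distance from the homogeneous quasimorphism $g\mapsto\lim_m\psi(g^m)/m$.

We need two published results.
\begin{itemize}
\item[(GH)] If $\Gamma$ is finitely generated and has infinitely many ends, then $\Aut(\Gamma)$ is acylindrically hyperbolic (A.~Genevois and C.~Horbez \cite[Theorem 1.1]{GH}). It therefore has a non-elementary acylindrical action on a hyperbolic graph \cite[Theorem 1.2]{Osi}. Such an action satisfies the condition WPD of \cite{BF}.
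\item[(BF)] Let $P$ act on a hyperbolic graph $Y$ with the condition WPD. Then the centraliser of each hyperbolic element is virtually cyclic. Moreover, there are a vertex $y$ and a quasimorphism $\psi$ on $P$, unbounded on some cyclic subgroup, with $|\psi(g)|\leq d(y,gy)$ for all $g$ (M.~Bestvina and K.~Fujiwara \cite[Propositions 2, 4, 5 and 6]{BF}).
\end{itemize}
The inequality in (BF) is read off from the definition in \cite[\S\,2]{BF}: the number $\psi(g)$ is a difference of two counting functions $c_{w,W}(y,gy)$, each lying between $0$ and $d(y,gy)$.

\begin{lm}\label{quasi}
Let $B$ be a finitely generated group that is the free product of two nontrivial groups, not both of order $2$. For each $n\geq0$, there is a nonzero homogeneous quasimorphism on $\Aut(B^{*n+1})$ that vanishes on $\Aut(B^{*n})$.
\end{lm}

\begin{proof}
The group $B^{*n+1}$ has infinitely many ends, so (GH) and (BF) apply to its automorphism group. Let $q$ be the homogenisation of $\psi$. It is nonzero, and
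$$|q(g)|\leq\lim_{m\to\infty}d(y,g^my)/m.$$
So $q(g)\neq0$ forces $g$ to be hyperbolic.

An element of $\Aut(B^{*n})$ commutes with the group of inner automorphisms of the last copy of $B$, extended by the identity. That group is isomorphic to $B$, which is not virtually cyclic. By (BF), the element is not hyperbolic, and $q$ vanishes on it.
\end{proof}

\subsection{Infinite free products}

\begin{rem}
It is a familiar fact that unbounded commutator length in a sequence of groups enlarges the abelianisation of their direct product. We use a relative form of this observation.
\end{rem}

\begin{proof}[Proof of Theorem \ref{B}]
Infinitely many isomorphism types occur among the $G_l$. Arrange these types in disjoint pairs, and let $B_k$ be the free product of all the $G_l$ whose type lies in the $k$-th pair. Then $G=\ast_{k\geq1}B_k$, and each $B_k$ satisfies the hypothesis of Lemma \ref{quasi}.

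By Kurosh's theorem, an automorphism of $G^{*m}$ sends each indecomposable factor onto a conjugate of an isomorphic factor. So the normal closure of $\ast_{k'\neq k}B_{k'}^{*m}$ is characteristic. Passing to the quotient gives homomorphisms
$$\rho_k:\Aut(G^{*m})\to\Aut(B_k^{*m}),$$
compatible with stabilisation.

Fix $n\geq0$. For each $k$, take a quasimorphism $q_k$ on $\Aut(B_k^{*n+1})$ as in Lemma \ref{quasi}. It is homogeneous and nonzero, hence unbounded. After rescaling it, we may assume that its defect is at most $1/k$ and that $q_k(g_k)=1$ for some $g_k$.

Let $V$ be the vector space of real sequences modulo those that tend to $0$. Since the defects tend to $0$, the formula
$$u(\varphi)=\big(q_k(\rho_k(\varphi))\big)_{k\geq1}$$
defines a homomorphism $u:\Aut(G^{*n+1})\to V$. It is trivial on $\Aut(G^{*n})$. For $i\geq1$, the map $H_i(u)$ therefore factors through the cokernel of $\alpha^G_{n,i}$.

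Partition the positive integers into infinitely many infinite sets $I_1,I_2,\dots$. Let $\varphi_j$ be the automorphism of $G^{*n+1}=\ast_kB_k^{*n+1}$ that acts by $g_k$ on the $k$-th factor for $k\in I_j$, and by the identity on the other factors. The $\varphi_j$ commute, and $u(\varphi_j)$ is the class of the indicator function of $I_j$. These classes are linearly independent. So the $\varphi_j$ generate a free abelian group $L$ of infinite rank on which $u$ is injective.

The composite
$$\Lambda^iL=H_i(L)\longrightarrow\mathrm{coker}\,\alpha^G_{n,i}\longrightarrow H_i(V)=\Lambda^i_\Z V$$
is the $i$-th exterior power of an injection of torsion-free abelian groups, and is thus injective. Hence the cokernel contains $\Lambda^iL$, which is free abelian of infinite rank.
\end{proof}

\end{document}
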